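\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cc}{\mathcal C}
\newcommand{\ch}{\mathcal H}
\newcommand{\ci}{\mathcal I}
\newcommand{\ck}{\mathcal K}
\newcommand{\cl}{\mathcal L}

\begin{document}

\title{Degree conditions for clique-free transversals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let the vertex set of a graph of maximum degree $\Delta$ be divided into parts. We ask how large the parts must be in order that some choice of one vertex from each part spans no $K_s$. Using the topological version of Hall's theorem, we show that parts of size $\frac{s}{(s-1)^2}\Delta$ suffice. This matches a construction of Szab\'o and Tardos, and proves their conjecture on $K_s$-free transversals for every $s$. Previously it was known for $s=2$, where it is Haxell's theorem, and asymptotically as $s\to\infty$. We also give a nearly optimal condition for the existence of a transversal of prescribed degeneracy. In particular, parts of size $\frac67\Delta$ guarantee an acyclic transversal.
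\end{abstract}

\maketitle

\section{Independent transversals and $K_s$-free transversals}

The problems considered here originate in a question of Bollob\'as, Erd\H{o}s and Szemer\'edi \cite{bes}. Let $V_1,\ldots,V_m$ be a partition of the vertex set of a graph $G$. A \emph{transversal} is a set containing exactly one vertex from each part. How large should the parts be, in terms of the maximum degree of $G$, to guarantee an independent transversal? The answer was given by Haxell \cite{haxell}. Throughout, graphs are finite and $\Delta$ is a positive integer.

\begin{theorem}\label{thm:haxell}
If $G$ has maximum degree at most $\Delta$ and all parts have size at least $2\Delta$, then there is an independent transversal.
\end{theorem}

Szab\'o and Tardos \cite{st} showed that $2\Delta$ cannot be lowered, and went on to study transversals that are allowed to span edges, but not a given graph $H$. Call a set of vertices \emph{$H$-free} if the graph it induces has no subgraph isomorphic to $H$. Let $p(\Delta,H)$ be the least integer $p$ such that every graph of maximum degree at most $\Delta$, partitioned into parts of size at least $p$, has an $H$-free transversal. Thus $p(\Delta,K_2)=2\Delta$. If $H$ is $r$-regular on $s$ vertices and $r$ divides $\Delta$, then a construction from \cite{st} gives
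\begin{equation}\label{eq:stlower}
p(\Delta,H)\ge \frac{s}{(s-1)r}\,\Delta .
\end{equation}
Szab\'o and Tardos conjectured that for complete graphs this is the truth:

\begin{conjecture}\label{conj:st}
If $s\ge2$ and $s-1$ divides $\Delta$, then
\[
p(\Delta,K_s)=\left\lceil \frac{s}{(s-1)^2}\,\Delta\right\rceil .
\]
\end{conjecture}

There are two earlier upper bounds. By a theorem of Lov\'asz \cite{lovasz}, the vertices of $G$ can be split into $s-1$ sets, each inducing maximum degree at most $\lfloor\frac{\Delta}{s-1}\rfloor$. Theorem \ref{thm:haxell}, applied to the union of these induced graphs, gives $p(\Delta,K_s)\le 2\lfloor\frac{\Delta}{s-1}\rfloor$ for $\Delta\ge s-1$. Harris and Srinivasan \cite{hs} used a resampling algorithm to show that parts of size $(1+o(1))\Delta/s$ suffice, where the $o(1)$ term tends to $0$ as $s\to\infty$. To our knowledge the conjecture has remained open for each $s\ge3$. For triangles, the known bounds were about $\frac34\Delta$ and $\Delta$.

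Our main result is:

\begin{theorem}\label{thm:main}
Let $s\ge2$, and let $G$ be a graph of maximum degree at most $\Delta$ whose vertex set is partitioned into parts of size at least $\frac{s}{(s-1)^2}\Delta$. Then $G$ has a $K_s$-free transversal.
\end{theorem}

Together with the Szab\'o--Tardos construction, this proves Conjecture \ref{conj:st}. Without the divisibility assumption we get:

\begin{theorem}\label{thm:value}
For all $s\ge2$ and $\Delta\ge s-1$,
\[
\left\lceil \frac1{s-1}\left\lfloor \frac{s\Delta}{s-1}\right\rfloor\right\rceil
\le p(\Delta,K_s)\le
\left\lceil \frac{s\Delta}{(s-1)^2}\right\rceil .
\]
\end{theorem}

The two bounds coincide when $s-1$ divides $\Delta$, and they never differ by more than $1$. For example, $p(\Delta,K_3)=\lceil\frac34\Delta\rceil$ whenever $\Delta\ge2$ and $\Delta\not\equiv3 \pmod 4$.

Theorem \ref{thm:main} can also be viewed as a sharp extension of Theorem \ref{thm:haxell} to hypergraphs. Two distinct vertices of a hypergraph are \emph{neighbors} if some edge contains both, and a set is \emph{independent} if it contains no edge.

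\begin{theorem}\label{thm:hyper}
Let $\ch$ be a hypergraph with partitioned vertex set, let $s\ge2$, and suppose that
\begin{enumerate}
\item every edge has at least $s$ vertices,
\item every vertex has at most $\Delta$ neighbors, and
\item every part has size at least $\frac{s}{(s-1)^2}\Delta$.
\end{enumerate}
Then $\ch$ has an independent transversal.
\end{theorem}

\begin{proof}
Let $G$ be the graph whose edges are the pairs of neighbors in $\ch$. Every edge of $\ch$ spans a complete subgraph of $G$. So the $K_s$-free transversal provided by Theorem \ref{thm:main} is independent in $\ch$.
\end{proof}

What can be said when the forbidden graph is not complete? Recall that a graph is \emph{$(r-1)$-degenerate} if it has no non-empty subgraph of minimum degree at least $r$. We shall show that all such subgraphs can be excluded at once, at a small additional cost. Write
\[
c_r=\frac12+\frac23+\cdots+\frac r{r+1},
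\]
and note that $c_r\ge r-\ln(r+1)$.

\begin{theorem}\label{thm:degenerate}
Let $r\ge1$, and let $G$ be a graph of maximum degree at most $\Delta$ whose vertex set is partitioned into parts of size at least $\Delta/c_r$. Then some transversal induces an $(r-1)$-degenerate graph.
\end{theorem}

For $r=1$ this is again Theorem \ref{thm:haxell}. For $r=2$ it says that parts of size $\frac67\Delta$ guarantee an acyclic transversal, improving the bound $\Delta$ proved in \cite{st}. In general it gives $p(\Delta,H)\le\lceil\Delta/c_r\rceil$ for every graph $H$ of minimum degree $r$. So for regular $H$ of any order, the coefficient of $\Delta$ in \eqref{eq:stlower} is correct up to a factor $1+O(\frac{\log r}{r})$.

We follow the scheme used by Aharoni, Berger, Kotlar and Ziv \cite{abkz} for matchings in $3$-partite hypergraphs. A degree condition is converted into a lower bound on the connectivity of a complex, and the topological Hall theorem converts this bound into a transversal. (A related use of Sperner's lemma appears in \cite{st}.) In \cite{abkz} the connectivity is estimated by playing Meshulam's game in an order adapted to a staircase of degrees. We prove Theorem \ref{thm:degenerate} in the same way, using the hypergraph form of the game.

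For $K_s$ this argument loses a logarithmic term. To remove it we turn to the eigenvalue method, which goes back to Garland \cite{garland}. It was applied to independence complexes of graphs by Aharoni, Berger and Meshulam \cite{abm}, and to complexes with larger minimal non-faces by Lew \cite{lew}. The new step is to compare the coboundary operator of the whole vertex set with the coboundary operators of the neighborhoods of single vertices.

\section{Topological tools}

All complexes are finite and contain the empty face. For a complex $\cc$, the \emph{connectivity} $\eta(\cc)$ is the least $h\ge0$ for which the reduced homology group $\tilde H_{h-1}(\cc;\mathbb R)$ is non-zero. If there is no such $h$ then $\eta(\cc)=\infty$. In particular $\eta(\{\emptyset\})=0$, and a cone has infinite connectivity. Rational coefficients give the same parameter.

\begin{notation}
For a set $U$ of vertices, $\cc[U]$ is the complex of faces of $\cc$ contained in $U$. Given parts $V_1,\ldots,V_m$ and $I\subseteq\{1,\ldots,m\}$, put $V_I=\bigcup_{i\in I}V_i$. We abbreviate $\sigma\cup\{v\}$ and $\sigma\setminus\{v\}$ to $\sigma+v$ and $\sigma-v$.
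\end{notation}

The topological Hall theorem is implicit in Aharoni and Haxell \cite{ah}. The homological form we need is due to Meshulam \cite{me1,me2}.

\begin{theorem}\label{thm:hall}
Let $V_1,\ldots,V_m$ be a partition of the vertex set of a complex $\cc$. If $\eta(\cc[V_I])\ge|I|$ for every non-empty $I\subseteq\{1,\ldots,m\}$, then some transversal is a face of $\cc$.
\end{theorem}

We shall bound $\eta$ from below in two ways. The first is by linear algebra. Fix a linear order on a finite set $V$, and for $w\in\tau\subseteq V$ let
\[
\varepsilon(\tau,w)=(-1)^{|\{v\in\tau\,:\,v<w\}|}.
\]
Let $C_h$ be the space of real functions on the $h$-subsets of $V$, with the standard inner product. For $U\subseteq V$ define $d_U\colon C_h\to C_{h+1}$ by
\[
(d_U\varphi)(\tau)=\sum_{w\in\tau\cap U}\varepsilon(\tau,w)\,\varphi(\tau-w),
\]
and let $\partial_U$ be the adjoint of $d_U$. Then $\partial_V$ is the boundary operator of the augmented chain complex of the simplex on $V$. The following identity is standard.

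\begin{lemma}\label{lem:identity}
For every $U\subseteq V$ and $\varphi\in C_h$,
\[
\|d_U\varphi\|^2+\|\partial_U\varphi\|^2=|U|\,\|\varphi\|^2 .
\]
\end{lemma}

\begin{proof}
Write $d_w,\partial_w$ for the operators associated with $\{w\}$. The operator $d_w\partial_w$ is the projection on the sets containing $w$, and $\partial_wd_w$ is the projection on the other sets. So their sum is the identity.

Let $v\ne w$. Both $d_v\partial_w$ and $\partial_wd_v$ annihilate the indicator of $\sigma$, unless $w\in\sigma$ and $v\notin\sigma$. In that case they send it to the indicator of $\sigma-w+v$, with opposite signs. So their sum is $0$.

Summing over all $v,w\in U$, we find that $d_U\partial_U+\partial_Ud_U$ is $|U|$ times the identity. Apply this to $\varphi$ and take the inner product with $\varphi$.
\end{proof}

The second way is Meshulam's game \cite{me2}, in its version for hypergraphs. A \emph{clutter} is a hypergraph whose edges are non-empty, none containing another. Let $\ci(\ch)$ be the complex of independent sets of a clutter $\ch$. The game is played on $\ch$ by two players, CON and NON. In each round CON offers an edge $e$ of the current clutter, with $|e|\ge2$, and NON picks one of two replies.

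\begin{enumerate}
\item \emph{Deletion.} The edge $e$ is removed and its vertices stay. The new clutter is denoted by $\ch-e$.
\item \emph{Explosion.} The vertices of $e$ are removed, and the new edges are the minimal sets among the sets $f\setminus e$, where $f\ne e$ is an edge. The new clutter is denoted by $\ch/e$, and CON earns $|e|-1$ points.
\end{enumerate}

If at some stage there is a vertex lying in no edge, then the game stops and the score is $\infty$. Otherwise it ends when no edge of size at least $2$ is left, and the score is the number of points earned. Let $\Psi(\ch)$ be the largest score that CON can guarantee. The next bound is known (see, e.g., \cite{bg}). We include the short proof.

\begin{theorem}\label{thm:game}
$\eta(\ci(\ch))\ge\Psi(\ch)$ for every clutter $\ch$.
\end{theorem}

\begin{proof}
We use induction on the number of edges. If some vertex lies in no edge then $\ci(\ch)$ is a cone. If not, and all edges are singletons, then $\Psi(\ch)=0$.

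In the remaining case let $e$ be an optimal offer for CON, and put $\cl=\ci(\ch/e)$. Denote by $\bar e$ the simplex on $e$ and by $\partial\bar e$ its boundary. The complex $\ci(\ch-e)$ is the union of $\ci(\ch)$ and the contractible join $\bar e*\cl$, and these two complexes intersect in $\partial\bar e*\cl$. Since $\partial\bar e$ is a sphere of dimension $|e|-2$, the Mayer--Vietoris sequence gives, for every $j$, an exact sequence
\[
\tilde H_{j-|e|+1}(\cl)\longrightarrow\tilde H_j(\ci(\ch))\longrightarrow\tilde H_j(\ci(\ch-e)).
\]
Hence $\eta(\ci(\ch))\ge\min\{\eta(\ci(\ch-e)),\,\eta(\cl)+|e|-1\}$. By the induction hypothesis this is at least $\min\{\Psi(\ch-e),\,\Psi(\ch/e)+|e|-1\}=\Psi(\ch)$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:value}}

Denote by $\ck_s(G)$ the complex of $K_s$-free sets of vertices of $G$, and by $N(z)$ the set of neighbors of a vertex $z$.

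\begin{lemma}\label{lem:clique}
If $s\ge2$ and $G$ is a graph on $n$ vertices with maximum degree at most $\Delta$, then
\[
\eta(\ck_s(G))\ge\frac{(s-1)^2}{s}\cdot\frac n\Delta .
\]
\end{lemma}

\begin{proof}
Write $V=V(G)$ and $\ck=\ck_s(G)$, and suppose that $\tilde H_{h-1}(\ck;\mathbb R)\ne0$. We have to show that $n\le\frac{s}{(s-1)^2}\Delta h$.

Choose a non-zero $(h-1)$-dimensional cycle of $\ck$ that is orthogonal to all boundaries of $\ck$, and regard it as an element $\varphi$ of $C_h$. Then
\begin{enumerate}
\item[(a)] $\varphi(\sigma)=0$ whenever $\sigma$ contains a $K_s$,
\item[(b)] $\partial_V\varphi=0$, and
\item[(c)] $(d_V\varphi)(\tau)=0$ for every face $\tau$ of $\ck$ of size $h+1$.
\end{enumerate}
Property (c) holds because $(d_V\varphi)(\tau)$ is the inner product of $\varphi$ with the boundary of $\tau$. In what follows $\tau$ ranges over subsets of $V$ of size $h+1$. By (b), (c) and Lemma \ref{lem:identity} with $U=V$,
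\begin{equation}\label{eq:global}
n\|\varphi\|^2=\sum_{\tau\notin\ck}(d_V\varphi)(\tau)^2 .
\end{equation}
We estimate the right hand side by means of the operators $d_{N(z)}$.

\medskip
\textbf{Claim 1:} If $\tau\notin\ck$ then
\[
(d_V\varphi)(\tau)^2\le\frac{s}{(s-1)^2}\sum_{z\in\tau}(d_{N(z)}\varphi)(\tau)^2 .
\]

\begin{proof}[Proof of Claim 1]
Let $Q\subseteq\tau$ be a clique of size $s$. For $w\in\tau$ put $a_w=\varepsilon(\tau,w)\varphi(\tau-w)$. If $w\notin Q$ then $\tau-w$ contains $Q$, so $a_w=0$ by (a). Therefore the number $S=(d_V\varphi)(\tau)$ equals $\sum_{w\in Q}a_w$. For $z\in Q$ we have $N(z)\cap Q=Q-z$, and hence
\[
(d_{N(z)}\varphi)(\tau)=S-a_z .
\]
The sum of these $s$ numbers is $(s-1)S$. By the Cauchy--Schwarz inequality,
\[
(s-1)^2S^2\le s\sum_{z\in Q}(d_{N(z)}\varphi)(\tau)^2 .
\]
Adding the non-negative terms with $z\in\tau\setminus Q$ gives the claim.
\end{proof}

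For $z\in V$ let $\varphi_z\in C_h$ agree with $\varphi$ on the sets containing $z$, and vanish on the other sets.

\medskip
\textbf{Claim 2:} For every $z\in V$,
\[
\sum_{\tau\ni z}(d_{N(z)}\varphi)(\tau)^2\le\Delta\|\varphi_z\|^2 .
\]

\begin{proof}[Proof of Claim 2]
Let $z\in\tau$. Since $z\notin N(z)$, each of the sets $\tau-w$ with $w\in\tau\cap N(z)$ contains $z$. Thus $(d_{N(z)}\varphi)(\tau)=(d_{N(z)}\varphi_z)(\tau)$. It follows that the sum in question is at most $\|d_{N(z)}\varphi_z\|^2$. By Lemma \ref{lem:identity} this is at most $|N(z)|\,\|\varphi_z\|^2\le\Delta\|\varphi_z\|^2$.
\end{proof}

Every set in the support of $\varphi$ has $h$ elements, so $\sum_{z\in V}\|\varphi_z\|^2=h\|\varphi\|^2$. Combining this with \eqref{eq:global} and the two claims, we obtain
\[
n\|\varphi\|^2
\le\frac{s}{(s-1)^2}\sum_{z\in V}\sum_{\tau\ni z}(d_{N(z)}\varphi)(\tau)^2
\le\frac{s}{(s-1)^2}\,\Delta h\,\|\varphi\|^2 .
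\]
Since $\varphi\ne0$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $V_1,\ldots,V_m$ be the parts, and let $I$ be a non-empty set of indices. We have $\ck_s(G)[V_I]=\ck_s(G[V_I])$. The graph $G[V_I]$ has maximum degree at most $\Delta$, and it has at least $\frac{s}{(s-1)^2}\Delta|I|$ vertices. By Lemma \ref{lem:clique}, $\eta(\ck_s(G)[V_I])\ge|I|$. Theorem \ref{thm:hall} now yields a transversal belonging to $\ck_s(G)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:value}]
The upper bound is Theorem \ref{thm:main}. For the lower bound we use the construction of Szab\'o and Tardos \cite{st}, presented by the gluing method of Haxell and Wdowinski \cite{hw}.

Put $r=s-1$, $t=\lfloor\Delta/r\rfloor\ge1$ and $n=\Delta+t=\lfloor s\Delta/r\rfloor$. Since $st\le n<s(t+1)$, there is a complete $s$-partite graph $F$ on $n$ vertices whose classes $U_1,\ldots,U_s$ have size $t$ or $t+1$. Its maximum degree is $n-t=\Delta$. Let $p=\lceil n/r\rceil-1$, so that $rp\le n-1$.

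By a \emph{bad system} we mean a disjoint union of copies of $F$, together with a partition of its vertices for which there is no $K_s$-free transversal. The graph $F$, partitioned into its classes, is a bad system. We need one in which all parts have size at least $p$. If $p\le t$ then $F$ itself will do, so assume that $|U_i|\le p$ for all $i$. The \emph{deficit} of a system is the sum of $\max(p-|P|,0)$ over its parts $P$.

We first show that for each $i$ there is a bad system $\mathcal S_i$ of deficit less than $|U_i|$. Suppose we have a bad system of deficit at least $|U_i|$. Add to it a new copy of $F$. Distribute the new copy of $U_i$ among the old parts so as to lower their deficit by $|U_i|$, and make the other $r$ classes of the new copy into new parts. These new parts have total deficit
\[
rp-(n-|U_i|)\le|U_i|-1,
\]
so the deficit has decreased. The new system is bad. Indeed, a transversal that uses a vertex of the new $U_i$ meets all classes of the new copy of $F$, and any other transversal contains a transversal of the old system. Repeating this step produces $\mathcal S_i$.

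Now take disjoint copies of $\mathcal S_1,\ldots,\mathcal S_s$ and one more copy of $F$. For each $i$, distribute the class $U_i$ of this last copy among the parts of $\mathcal S_i$, so that all of them reach size at least $p$. A transversal that avoids one of these $s$ classes contains a transversal of some $\mathcal S_i$, and hence a $K_s$. A transversal that meets all of them also contains a $K_s$. Thus $p(\Delta,K_s)\ge p+1=\lceil n/r\rceil$.
\end{proof}

\section{Proof of Theorem \ref{thm:degenerate}}

Given a graph $G$ and $r\ge1$, let $\ch_r(G)$ be the clutter on $V(G)$ whose edges are the minimal non-empty sets $Q$ for which $G[Q]$ has minimum degree at least $r$. The faces of $\ci(\ch_r(G))$ are exactly the sets inducing $(r-1)$-degenerate graphs.

\begin{lemma}\label{lem:degenerate}
If $G$ is a graph on $n$ vertices with maximum degree at most $\Delta$, then $\Psi(\ch_r(G))\ge c_rn/\Delta$.
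\end{lemma}

\begin{proof}
In every round CON offers an edge of the largest current size. Fix a play in which she does so. We may assume that its score is finite, so that at every stage each remaining vertex lies in an edge.

If $T$ is the union of the edges exploded so far, then every current edge has the form $Q\setminus T$ for an edge $Q$ of $\ch_r(G)$. The largest size of an edge never increases during the play. For $k\ge1$ let $T_k$ be the union of all exploded edges of size greater than $k$. By the rule CON follows, $T_k$ is the set of vertices that have been removed at the first stage at which all edges have size at most $k$.

\medskip
\textbf{Claim 3:} For $1\le k\le r$, every vertex of $G$ has at least $r+1-k$ neighbors in $T_k$.

\begin{proof}[Proof of Claim 3]
Suppose first that $v\in T_k$. The exploded edge containing $v$ came from an edge $Q$ of $\ch_r(G)$, and after that explosion all of $Q$ had been removed. So $v\in Q\subseteq T_k$, and $v$ has at least $r$ neighbors in $T_k$.

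Suppose next that $v\notin T_k$. At the stage mentioned above, $v$ lies in an edge $Q\setminus T_k$ of size at most $k$. It has at least $r$ neighbors in $Q$, and at most $k-1$ of them are outside $T_k$.
\end{proof}

A vertex of $T_k$ has at most $\Delta$ neighbors, so Claim 3 gives
\begin{equation}\label{eq:staircase}
|T_k|\ge(r+1-k)\frac n\Delta\qquad(1\le k\le r).
\end{equation}
An exploded edge $e$ earns
\[
|e|-1=\sum_{k=1}^{|e|-1}\frac{|e|}{k(k+1)}
\]
points, and the exploded edges are pairwise disjoint. By \eqref{eq:staircase}, the score is therefore
\[
\sum_{k\ge1}\frac{|T_k|}{k(k+1)}
\ge\frac n\Delta\sum_{k=1}^r\frac{r+1-k}{k(k+1)}
=\frac n\Delta\sum_{j=1}^r\sum_{k=1}^j\frac1{k(k+1)}
=\frac n\Delta\sum_{j=1}^r\frac j{j+1}.
\]
The last sum is $c_r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:degenerate}]
Let $\cc=\ci(\ch_r(G))$. For every non-empty set $I$ of indices we have $\cc[V_I]=\ci(\ch_r(G[V_I]))$. By Theorem \ref{thm:game} and Lemma \ref{lem:degenerate},
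\[
\eta(\cc[V_I])\ge c_r|V_I|/\Delta\ge|I| .
\]
The result follows from Theorem \ref{thm:hall}.
\end{proof}

\section{Possible generalizations}

The proof of Claim 1 relies on every vertex of the forbidden graph being adjacent to all the others. For regular graphs that are not complete we have only the bound of Theorem \ref{thm:degenerate}, and we do not know whether \eqref{eq:stlower} is sharp.

\begin{question}
Let $H$ be a connected $r$-regular graph on $s$ vertices. Do parts of size $\frac{s}{(s-1)r}\Delta$ always guarantee an $H$-free transversal?
\end{question}

It is also possible that among the graphs of minimum degree $r$ the clique is the only one that matters for the threshold. The following would be a common strengthening of Theorems \ref{thm:main} and \ref{thm:degenerate}.

\begin{question}
Do parts of size $\frac{r+1}{r^2}\Delta$ always guarantee an $(r-1)$-degenerate transversal?
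\end{question}

For $r=2$ this asks whether the coefficient for acyclic transversals, which now lies between $\frac34$ and $\frac67$, equals $\frac34$.

\begin{remark}
Theorem \ref{thm:main} has a weighted form. Suppose that $w$ is a non-negative function on $V(G)$, with $w(N(v))\le1$ for every vertex $v$ and $w(V_i)\ge\frac{s}{(s-1)^2}$ for every part $V_i$. Then there is a $K_s$-free transversal. Indeed, these linear inequalities have rational coefficients, so we may take $w$ to be rational, with common denominator $D$. Replace each vertex $v$ by $Dw(v)$ pairwise non-adjacent copies, and apply Theorem \ref{thm:main} with $\Delta=D$.
\end{remark}

Finally, the bounds in Theorem \ref{thm:value} differ when $s-1$ divides $\lfloor\frac{s\Delta}{s-1}\rfloor$ but does not divide $\Delta$. We expect the lower bound to be the correct one.

\begin{conjecture}
For all $s\ge2$ and $\Delta\ge s-1$,
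\[
p(\Delta,K_s)=\left\lceil \frac1{s-1}\left\lfloor \frac{s\Delta}{s-1}\right\rfloor\right\rceil .
\]
\end{conjecture}

\end{document}
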